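\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\FR}{\textnormal{(F$\mathbf{R}$)}}

\title[Property (FA) and real trees]{On Property (FA) and Real Trees for Finitely Presented Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely presented group with Property~(FA) which acts on a real tree without a fixed point. This settles the finitely presented case of a question of Shalen. The group can be chosen to be torsion-free and hyperbolic, and to fix a point whenever it acts on a CAT(0) cube complex. We also prove that the ratios of translation lengths on real trees which can be forced by a finite presentation are exactly the positive computable numbers.
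\end{abstract}

\maketitle

\section{Introduction}

A group has {\it Property (FA)} if it fixes a point whenever it acts on a simplicial tree, and {\it Property \FR} if the same holds for $\R$-trees. (All actions on metric spaces are isometric.) By Bass--Serre theory \cite{S}, a finitely generated group fails to have Property~(FA) exactly when it {\it splits}, that is, when it is a non-trivial amalgam or an HNN extension. A central aim of the theory of $\R$-trees is to turn an action without a fixed point into a splitting. This is known to be possible when
\begin{enumerate}
\item the group is finitely presented and the action comes from a $\Lambda$-tree, where $\Lambda\subset\R$ has rational rank one (Gillet and Shalen \cite{GS});
\item the group is finitely presented and the action is stable (Rips; Bestvina and Feighn \cite{BF});
\item the group is finitely generated and the arc stabilizers are suitably restricted, for instance finite of bounded order (Sela \cite{Sela}; Guirardel \cite{Gui}).
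\end{enumerate}

Shalen \cite[Question~A]{shalen} asked whether a finitely generated group without Property~\FR\ always splits. Cornulier and Kar \cite{CK} pointed out that, if so, every finitely generated group with Property~(FA) would be a quotient of a finitely presented one. Both statements were disproved by Dunwoody and Minasyan \cite{DM}; see Minasyan \cite{M} for a stronger, published version. These counterexamples are direct limits of amalgams, and all finitely presented groups mapping onto them do split. They therefore leave the following case of Shalen's question untouched.

\begin{question}\label{q}
Does Property (FA) imply Property \FR\ for finitely presented groups?
\end{question}

A positive answer was conjectured in \cite{DM} (see also Remark~\ref{dun}). We show that the answer is negative.

\begin{theorem}\label{t1}
There is a finitely presented group with Property~(FA) which acts on an $\R$-tree without a fixed point.
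\end{theorem}

The reason is that a finite presentation can force translation lengths to be incommensurable. We write $\|g\|=\inf_p d(p,gp)$ for the translation length of an isometry $g$. A real number is {\it computable} if some algorithm approximates it to any requested precision.

\begin{theorem}\label{rigid}
Let $\Lambda$ be a dense subgroup of $\R$ generated by finitely many computable numbers. There are a finitely presented group $G$ and an embedding $y\mapsto t_y$ of $\Lambda$ into $G$ such that
\begin{itemize}
\item $G$ acts on an $\R$-tree with $\|t_y\|=|y|$ for all $y\in\Lambda$, and with all translation lengths in $\Lambda$;
\item for every action of $G$ on an $\R$-tree without a fixed point, there is $\kappa>0$ such that $\|t_y\|=\kappa|y|$ for all $y\in\Lambda$.
\end{itemize}
\end{theorem}

\begin{example}
With $\Lambda=\Z+\sqrt2\,\Z$, we see that the result (1) above fails in rank two. With $\Lambda=\Z+\pi\Z$, we obtain a finitely presented group which does not have Property~\FR, but fixes a point in every action on an $\R$-tree whose translation lengths are algebraic numbers.
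\end{example}

The appearance of computability is unavoidable.

\begin{theorem}\label{comp}
For a real number $\alpha>0$, the following are equivalent
\begin{itemize}
\item $\alpha$ is computable;
\item some finitely presented group without Property~\FR\ has elements $a,b$ satisfying $\|b\|=\alpha\|a\|>0$ in each of its actions on an $\R$-tree without a fixed point.
\end{itemize}
\end{theorem}

One might hope to recover a positive answer to Question \ref{q} by passing to a finite index subgroup, or by accepting a cube complex in place of a simplicial tree.

\begin{definition}
A group has {\it Property (FW)} if each of its cellular actions on a CAT(0) cube complex, of finite or infinite dimension, has a fixed point.
\end{definition}

Property (FW) follows from Kazhdan's Property (T), and implies that all finite index subgroups have Property (FA); see \cite{Cfw}.

\begin{theorem}\label{fw}
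The group $G$ in Theorem \ref{rigid} can be chosen with Property~(FW).
\end{theorem}

Fioravanti \cite[Section~1]{F} observed that one of Minasyan's groups fixes a point in every action on a {\it finite-dimensional} CAT(0) cube complex. We know of no earlier example, even a finitely generated one, of a group with Property~(FW) and without Property~\FR.

Since our groups are finitely presented, the Rips construction applies to them. Thus neither hyperbolicity nor linearity restores the implication.

\begin{theorem}\label{hyp}
Among the groups acting on an $\R$-tree without a fixed point, there are
\begin{itemize}
\item a torsion-free hyperbolic group with Property (FW);
\item a finitely presented $C'(1/6)$ group with Property (FA), which embeds into $\textnormal{SL}_n(\Z)$ for some $n$.
\end{itemize}
\end{theorem}

Here is the idea behind Theorem \ref{rigid}. The group $G$ is generated by $\Lambda$ and one more element $h_0$, whose conjugates $t_yh_0t_y^{-1}$ for $|y|\le1$ all lie in one Kazhdan subgroup. Suppose that $G$ acts on a tree and that $\Lambda$ translates a line through a homomorphism $\chi:\Lambda\to\R$. Unless $\chi$ is a multiple of the inclusion, it is unbounded on $\Lambda\cap[-1,1]$; then $h_0$ fixes the whole line and $\chi$ extends to $G$, which we arrange to be impossible. Higman's embedding theorem lets us derive the infinitely many conditions on $h_0$ from finitely many relations. The main task is to show that the resulting group still acts on an $\R$-tree. For this we prove a general result (Proposition~\ref{glue}) which allows a point stabilizer to be enlarged and then replaced by a quotient.

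\begin{remark}\label{dun}
A positive answer to Question \ref{q} is announced in Dunwoody's preprint \cite{Dfp}. Theorem~\ref{t1} contradicts that statement. We have not tried to locate the discrepancy in \cite{Dfp}; our action is constructed directly in Section~\ref{strees}, with no limiting process.
\end{remark}

\begin{remark}
Some ingredients have precedents. Changing a vertex group is one of the moves in Dunwoody's folding sequences \cite{Dfold}, used in \cite{DM,M}, and his rectangle groups \cite{Drect} are finitely presented groups with unstable actions built around a dense action of $\Z^2$ on a line. The idea of forcing an irrational ratio was suggested by the groups of piecewise linear homeomorphisms in \cite{BNS} for which the complement of the Bieri--Neumann--Strebel invariant has isolated irrational points; by Brown \cite{Br}, such points correspond to actions on $\R$-trees. Those groups map onto $\Z$, and rectangle groups split.
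\end{remark}

\begin{remark}
If $\Lambda$ has rank two, then $G$ is generated by three elements. It can also be made to contain any given finitely presented group; see Remark~\ref{contain}.
\end{remark}

\section{Actions on real trees}\label{strees}

A {\it length function} on a group $\Gamma$ is a map $L:\Gamma\to\R$ such that $L(1)=0$, $L(g^{-1})=L(g)$, and the quantity $c(g,h)=\frac12(L(g)+L(h)-L(g^{-1}h))$ satisfies $c(g,k)\ge\min\{c(g,h),c(h,k)\}$. By Chiswell's theorem \cite[Theorem~2.4.6]{Ch}, the length functions are exactly the maps $g\mapsto d(o,go)$, where $\Gamma$ acts on an $\R$-tree with basepoint $o$. In such an action,
\begin{equation}\label{tl}
\|g\|=\max\{0,L(g^2)-L(g)\}.
\end{equation}

In this part, $\Lambda$ is any non-zero subgroup of $\R$. Let $W$ be the group of isometries of $\R$ generated by the translations $t_y:x\mapsto x+y$ ($y\in\Lambda$) and the reflection $w:x\mapsto-x$.

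\begin{definition}
A {\it line of groups} consists of a group $E$, an action of $W$ on $E$ by automorphisms, and subgroups $E_x$ ($x\in\Lambda$), such that
\begin{itemize}
\item $u\cdot E_x=E_{u(x)}$ for all $u\in W$ and $x\in\Lambda$;
\item for each $e\in E$, the set $I(e)=\{x\in\Lambda:e\in E_x\}$ is either empty, or $\Lambda$, or of the form $\Lambda\cap[a,b]$ with $a,b\in\Lambda$.
\end{itemize}
We then set $E_+=\bigcup_{x>0}(E_0\cap E_x)$ and $E_-=w\cdot E_+$.
\end{definition}

One should think of $I(e)$ as the part of the line fixed by $e$. The union defining $E_+$ is nested, so $E_+$ and $E_-$ are subgroups of $E_0$.

\begin{proposition}\label{glue}
Consider a line of groups, a group $P$, and a homomorphism $\varphi:E_0\rtimes\langle w\rangle\to P$ which is injective on the subset $E_+\cup E_-\cup\{w\}$. Then there are a group $\Gamma$ containing $P$, a homomorphism $y\mapsto T_y$ from $\Lambda$ to $\Gamma$, and an action of $\Gamma$ on an $\R$-tree, such that
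\begin{itemize}
\item[(a)] $\|T_y\|=|y|$, and all translation lengths belong to $\Lambda$;
\item[(b)] $\varphi(w)T_y\varphi(w)=T_{-y}$;
\item[(c)] $T_y\varphi(e)T_{-y}=\varphi(t_y\cdot e)$ whenever both $e$ and $t_y\cdot e$ lie in $E_0$.
\end{itemize}
\end{proposition}

As in van der Waerden's treatment of free products, $\Gamma$ will be a group of permutations of a set of reduced words. We first set these up, keeping the hypotheses of the proposition.

Identify $E_+\cup E_-\cup\{w\}$ with its image in $P$. Then $w\notin E_+$ and $E_-w=wE_+$. For $x\in\Lambda-\{0\}$ let $P_x=E_0\cap E_x$, viewed as a subgroup of $P$. For $g\in P_x$ write $g^x=t_{-x}\cdot g$; the map $g\mapsto g^x$ is an isomorphism $P_x\to P_{-x}$. We also put $g^0=g$. Since $I(g)$ is an interval and $I(g^x)=I(g)-x$, we have, for $x,y>0$,
\begin{equation}\label{conv}
g\in P_{x+y}\iff g\in P_x\text{ and }g^x\in P_y,
\end{equation}
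and in this case $g^{x+y}=(g^x)^y$. Note that $g^x\in E_-$ and $P_y\subset E_+$; it is the injectivity of $\varphi$ on $E_+\cup E_-$ that makes \eqref{conv} valid in $P$.

Let $M$ be the monoid obtained from the group $P$ by adjoining generators $\tau_x$ ($x\in\Lambda$, $x>0$), subject to the relations
\begin{equation}\label{mrel}
\tau_x\tau_y=\tau_{x+y},\qquad g\tau_x=\tau_xg^x\quad(g\in P_x).
\end{equation}
Set $\tau_0=1$ and $\tau_{-x}=w\tau_xw$. Conjugating by $w$ shows that \eqref{mrel} also holds when $x$ and $y$ are both negative. Every $m\in M$ is represented by a {\it word}
\begin{equation}\label{word}
g_0\tau_{x_1}g_1\cdots\tau_{x_n}g_n\qquad(n\ge0,\ g_i\in P,\ x_i>0).
\end{equation}
Its {\it type} is $(x_1,\dots,x_n)$. The {\it length} $|m|=\sum x_i$ only depends on $m$. We call $p$ a {\it prefix} of $m$ if $m\in pM$.

\begin{lemma}\label{monoid}
The monoid $M$ has the following properties.
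\begin{itemize}
\item[(i)] $P$ embeds into $M$. For $g\in P$ and $x>0$, we have $g\tau_x\in\tau_xP$ if and only if $g\in P_x$.
\item[(ii)] For each $x\in\Lambda\cap[0,|m|]$, the element $m$ has a prefix of length $x$, unique up to right multiplication by $P$.
\item[(iii)] If $pq=pq'$, then $q=q'$.
\item[(iv)] Any two elements $m,m'$ have a common prefix of maximal length.
\end{itemize}
\end{lemma}

\begin{proof}
The group $P_{x_1}\times\dots\times P_{x_n}$ acts on the words of type $(x_1,\dots,x_n)$ by {\it slides}: $(k_1,\dots,k_n)$ replaces each $g_i$ with $k_i^{x_i}g_ik_{i+1}^{-1}$, where the first factor is omitted for $i=0$ and the last one for $i=n$. A {\it subdivision} replaces a letter $\tau_{x+y}$ with $\tau_x1\tau_y$. Neither operation changes the element of $M$ represented.

Two words of the same type differ by a slide if and only if they do so after the same subdivision is made in both. Indeed, $(k,k')\in P_x\times P_y$ preserves the inserted letter $1$ exactly when $k'=k^x$. By \eqref{conv}, such pairs correspond to the elements $k\in P_{x+y}$, and they act on the neighbouring letters as $k$ does.

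Call two words equivalent if they can be subdivided into words of the same type which differ by a slide. Any two types with the same sum have a common refinement, so this is an equivalence relation. It is compatible with concatenation and contains the relations \eqref{mrel}, so it is equality in $M$. We conclude that
\begin{center}
\it two words of the same type are equal in $M$\\ if and only if they differ by a slide.
\end{center}

The cases $n=0$ and $n=1$ give (i). Existence in (ii) is obtained by subdividing. Now suppose that $pq=p'q'$ with $|p|=|p'|$. Represent $p,p'$ by words of a common type $(x_1,\dots,x_n)$, and $q,q'$ by words of a common type. Some slide $(k_1,k_2,\dots)$ takes the first concatenation to the second. Then $(k_1,\dots,k_n)$ takes the word for $p$ to a word which agrees with that for $p'$ except in the last letter. So $p'\in pP$, which proves (ii). If $p=p'$, use the same word \eqref{word} for both. The slide then preserves $g_0,\dots,g_{n-1}$, which successively forces $k_1=\dots=k_n=1$. Its remaining components take the word for $q$ to the word for $q'$. This proves (iii).

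It follows from (ii) and (iii) that, for $y\ge0$, the elements $pm,pm'$ have a common prefix of length $|p|+y$ if and only if $m,m'$ have one of length $y$. To prove (iv), we may truncate and subdivide so that $m,m'$ are given by words of the same type $(x_1,\dots,x_n)$. We argue by induction on $n$, the case $n=0$ being trivial. Let $g_0,g_0'$ be the first letters. For $0<y\le x_1$, by (i) and (ii), there is a common prefix of length $y$ if and only if $g_0^{-1}g_0'\in P_y$. If this holds for $y=x_1$, cancel the common prefix $g_0\tau_{x_1}$ and use induction. Otherwise, by the definition of a line of groups, the set of such $y$ is empty or has a largest element.
\end{proof}

Denote the maximal length in (iv) by $(m|m')$. By (ii) and (iii),
\begin{gather}
(pm|pm')=|p|+(m|m'),\label{shift}\\
(m|m'')\ge\min\{(m|m'),(m'|m'')\}.\label{ultra}
\end{gather}
Put $\delta(m,m')=|m|+|m'|-2(m|m')$. By \eqref{shift}, this function is invariant under left multiplication.

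Call $m$ {\it positive} if it has a prefix $\tau_x$ with $x>0$, {\it negative} if it has a prefix $\tau_x$ with $x<0$, and {\it neutral} otherwise. By Lemma~\ref{monoid}, a word \eqref{word} with $n\ge1$ is positive if and only if $g_0\in E_+$, and negative if and only if $g_0\in wE_+$. These two cases exclude each other, and left multiplication by $w$ exchanges them.

The word \eqref{word} is {\it reduced} if none of $g_1,\dots,g_{n-1}$ lies in $wE_+$. This condition is unaffected by slides, since $E_-wE_+=wE_+$, and by subdivisions, since $1\notin wE_+$. So it only depends on the element of $M$. Let $\cR$ be the set of reduced elements, and $\cR_0$ the set of those which are neutral. Clearly $P\cR=\cR$ and $w\cR_0=\cR_0$. For $x>0$, the product $\tau_xp$ is reduced if and only if $p$ is reduced and not negative.

\begin{lemma}\label{coord}
The map $(x,p)\mapsto\tau_xp$ is a bijection $\Lambda\times\cR_0\to\cR$. For $p,p'\in\cR_0$, we have
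\[
\delta(\tau_xp,\tau_yp')=\begin{cases}\delta(p,p')&\text{if }x=y,\\ |p|+|x-y|+|p'|&\text{if }x\ne y.\end{cases}
\]
\end{lemma}

\begin{proof}
We use the symmetry $w\tau_xp=\tau_{-x}wp$ throughout. Together with the last observation, it shows that the map takes values in $\cR$.

The formula for $x=y$ is the invariance of $\delta$. If $0\le x<y$, then $(\tau_xp|\tau_yp')=x+(p|\tau_{y-x}p')=x$, because $p$ is not positive. If $x<0<y$, then $(\tau_xp|\tau_yp')=0$, because no element is both positive and negative. The formula follows in these cases, and in the others by symmetry. With Lemma~\ref{monoid}(iii), it implies injectivity.

For surjectivity, it is enough to consider a positive element $m\in\cR$. Set $x=(m|\tau_{|m|})>0$ and write $m=\tau_xp$. As $m$ is reduced, $p$ is reduced and not negative. By maximality of $x$, it is not positive either.
\end{proof}

\begin{proof}[Proof of Proposition \ref{glue}]
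For $y\in\Lambda$, define a permutation $T_y$ of $\cR$ by
\[T_y(\tau_xp)=\tau_{x+y}p\qquad(x\in\Lambda,\ p\in\cR_0).\]
Then $y\mapsto T_y$ is a homomorphism, and $T_y$ preserves $\delta$ by Lemma~\ref{coord}. The group $P$ acts faithfully on $\cR$ by left multiplication, and also preserves $\delta$. Let $\Gamma$ be the group generated by all these permutations.

By \eqref{ultra}, the formula $L(\gamma)=\delta(1,\gamma(1))$ defines a length function on $\Gamma$. It takes values in $\Lambda$ and $L(T_y)=|y|$. Chiswell's theorem and \eqref{tl} give an action satisfying (a). The identity $w\tau_xp=\tau_{-x}wp$ gives (b).

Assertion (c) amounts to the equality $T_{-y}\,g=g^y\,T_{-y}$ for $y>0$ and $g\in P_y$. We first observe that
\begin{equation}\label{formula}
\text{if }m\in\cR,\ z=(m|\tau_y)\text{ and }m=\tau_zq,\quad\text{then }T_{-y}(m)=\tau_{z-y}q.
\end{equation}
Indeed, write $m=\tau_xp$ with $p\in\cR_0$. The pair $(z,q)$ is $(y,\tau_{x-y}p)$ if $x\ge y$, is $(x,p)$ if $0\le x<y$, and is $(0,\tau_xp)$ if $x<0$. In each case $\tau_{z-y}q=\tau_{x-y}p$.

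Now let $m,z,q$ be as in \eqref{formula}. Since $g\tau_y\in\tau_yP$, we have $(gm|\tau_y)=(gm|g\tau_y)=z$. Moreover $gm=\tau_zg^zq$. Applying \eqref{formula} to $gm$, we get
\[T_{-y}(gm)=\tau_{z-y}\,g^zq=g^y\tau_{z-y}\,q=g^y\,T_{-y}(m).\]
The middle equality is trivial if $z=y$; otherwise it is \eqref{mrel} for the element $g^y\in P_{-y}\subset P_{z-y}$.
\end{proof}

\section{The finite presentation}\label{sconstr}

From now on, $\Lambda$ is as in Theorem \ref{rigid}. Choose a basis $\lambda_1,\dots,\lambda_r$ of $\Lambda$ consisting of positive numbers. Dividing $\Lambda$ by the largest of them, we may assume that $1\in\Lambda$ and $0<\lambda_i\le1$. As the $\lambda_i$ are computable, the order on $\Lambda\cong\Z^r$ is decidable. Set $S=\Lambda\cap[-1,1]$. In this part, we prove the following.

\begin{proposition}\label{group}
There are a finitely presented group $G$, a homomorphism $y\mapsto t_y$ from $\Lambda$ to $G$, an element $h_0\in G$ and a subgroup $Q\subset G$ with Property (T), such that
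\begin{itemize}
\item[(A)] $G$ is generated by $h_0$ and the $t_y$;
\item[(B)] $t_yh_0t_y^{-1}\in Q$ for all $y\in S$;
\item[(C)] $\textnormal{Hom}(G,\R)=\{0\}$;
\item[(D)] $G$ acts on an $\R$-tree with $\|t_y\|=|y|$ for all $y$, and with all translation lengths in $\Lambda$.
\end{itemize}
\end{proposition}

We need a well-known consequence of Higman's theorem.

\begin{lemma}\label{higman}
A group with a recursively enumerable presentation, on finitely or countably many generators, embeds into a finitely presented group with Property~(T).
\end{lemma}

\begin{proof}
Such a group embeds into a finitely presented group $H$ (\cite{Hig}; see \cite[Theorems IV.3.1 and IV.7.1]{LS}). Let $K$ be a non-elementary hyperbolic group with Property~(T), such as a cocompact lattice in $\textnormal{Sp}(2,1)$. Every countable group embeds into a quotient of $K$ \cite{Del,Ol}; so let $\bar K$ be a quotient containing $H$. Lift the generators of $H$ to $K$, and impose on these lifts the finitely many relations of $H$. The resulting quotient $K'$ of $K$ is finitely presented and has Property~(T). The inclusion $H\to\bar K$ factors through $K'$, so $H$ embeds into $K'$.
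\end{proof}

We start with a line of groups. The set $S_i=\Lambda\cap[-1,1-\lambda_i]$ is infinite, decidable, and contains $0$. Choose a computable permutation $\pi_i$ of $S_i$ with a single orbit. Consider the letters $h_y$ ($y\in\Lambda$) and $c_{i,u}$ ($1\le i\le r$, $u\in W$), and attach to them the intervals
\[J(h_y)=[y-3,y+3],\qquad J(c_{i,u})=u([-1,1]).\]
Let $E$ be the group generated by these letters, with relations
\begin{equation}\label{erel}
c_{i,u}\,h_{u(y)}\,c_{i,u}^{-1}=h_{u(\pi_i(y))}\qquad(y\in S_i).
\end{equation}
The group $W$ acts on $E$ by $v\cdot h_y=h_{v(y)}$ and $v\cdot c_{i,u}=c_{i,vu}$. For $x\in\Lambda$, let $\Sigma_x$ be the set of letters whose interval contains $x$, and put $E_x=\langle\Sigma_x\rangle$. Finally, let $B$ be the subgroup generated by $\Sigma_0-\{h_3,h_{-3}\}$. It is invariant under $w$.

\begin{lemma}\label{line}
These data form a line of groups. The group $B\rtimes\langle w\rangle$ has a recursively enumerable presentation, and
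\[E_0\rtimes\langle w\rangle=(B\rtimes\langle w\rangle)\ast\langle h_3\rangle,\qquad E_+\subset B\ast\langle h_3\rangle.\]
\end{lemma}

\begin{proof}
The group $E$ is a multiple HNN extension of the free group on the $h_y$, in which the stable letter $c_{i,u}$ normalizes the free factor generated by the $h_z$ with $z\in u(S_i)$. Call a word in the letters and their inverses {\it normal} if it is freely reduced and has no subword $c_{i,u}^{\pm1}h_z^{\pm1}$ with $z\in u(S_i)$. By the normal form theorem for HNN extensions \cite[Section~IV.2]{LS}, each element of $E$ is represented by a unique normal word. This word is reached from any other representative by free cancellations and by using \eqref{erel} to move letters $h_z^{\pm1}$ to the left of stable letters.

Call a set of letters {\it closed} if, whenever it contains $c_{i,u}$, it contains all $h_z$ with $z\in u(S_i)$. The above operations do not leave a closed set $\Sigma$. Hence $\langle\Sigma\rangle$ consists of the elements whose normal word only involves $\Sigma$, and it is presented by those relations \eqref{erel} whose letters lie in $\Sigma$.

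If $z\in u(S_i)$, then $J(h_z)\supset J(c_{i,u})$. So each $\Sigma_x$ is closed. Therefore $I(e)$ is the intersection of $\Lambda$ with the intervals of the letters in the normal word of $e$. As $J$ is $W$-equivariant and its intervals have endpoints in $\Lambda$, we have a line of groups. Since $J(h_{-3})=[-6,0]$, the letter $h_{-3}$ does not occur in the normal word of an element of $E_+$.

If $c_{i,u}\in\Sigma_0$, then $u(S_i)\subset[-2,2]$. So $\Sigma_0-\{h_3,h_{-3}\}$ is closed, and $h_{\pm3}$ occur in no defining relation of $E_0$. Thus $E_0=B\ast\langle h_3\rangle\ast\langle h_{-3}\rangle$, where the last two factors are infinite cyclic and exchanged by $w$. This gives the stated decomposition. The presentation of $B$ just found, and the action of $w$ on its generators, are computable because the order on $\Lambda$ and the $\pi_i$ are.
\end{proof}

By Lemma \ref{higman}, we can embed $B\rtimes\langle w\rangle$ into a finitely presented group $Q$ with Property~(T). Let $q_1,\dots,q_s$ be non-trivial generators of $Q$. For $1\le j\le s$, define
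\[v_j(h)=h^{101j+1}\,w\,h^{101j+2}\,w\cdots w\,h^{101j+101}.\]
The involution $w$ occurs $100$ times, so $v_j(h)$ is a product of powers of $h$ and $whw$. Let $P$ be the quotient of $Q\ast\langle h_3\rangle$ by the relators $q_j^{-1}v_j(h_3)$, and let $\varphi$ be the composite map
\[E_0\rtimes\langle w\rangle=(B\rtimes\langle w\rangle)\ast\langle h_3\rangle\ \subset\ Q\ast\langle h_3\rangle\longrightarrow P.\]

\begin{lemma}\label{sc}
The group $Q$ embeds into $P$, and $\varphi$ is injective on $E_+\cup E_-\cup\{w\}$.
\end{lemma}

\begin{proof}
We use small cancellation over the free product $Q\ast\langle h_3\rangle$. Each relator has $202$ syllables. A whole syllable in $\langle h_3\rangle$ determines the relator, its orientation and the position in it, so pieces have at most three syllables. Hence the symmetrized set of relators satisfies $C'(1/6)$. By Greendlinger's lemma for free products \cite[Theorem~V.9.3]{LS}, the normal form of a non-trivial element of the kernel of $Q\ast\langle h_3\rangle\to P$ contains more than half of a cyclic permutation of a relator or its inverse. In particular, it has at least $48$ syllables equal to $w$. So $Q$ embeds into $P$.

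Define the {\it weight} of an element of $Q\ast\langle h_3\rangle$ as the number of its syllables lying in $Q-B$. Weight is subadditive and invariant under inversion. By Lemma~\ref{line}, the elements of $E_+$ have weight $0$; the element $w$ has weight $1$; and the elements of $E_-=wE_+w$ have weight at most $2$. So if $e,e'$ are distinct elements of $E_+\cup E_-\cup\{w\}$, then $e^{-1}e'$ has weight at most $4$, and is not in the kernel.
\end{proof}

\begin{proof}[Proof of Proposition \ref{group}]
Write $c_i=c_{i,\textnormal{id}}$ and $c_i'=t_{\lambda_i}\cdot c_i$. These letters lie in $B$, hence in $Q$, and so do the $h_y$ with $y\in S$. Let $G$ be the quotient of $Q\ast\{t_y:y\in\Lambda\}\cong Q\ast\Z^r$ by the finitely many relations
\begin{itemize}
\item[(1)] $t_{\lambda_i}h_0t_{\lambda_i}^{-1}=h_{\lambda_i}$ and $t_{\lambda_i}c_it_{\lambda_i}^{-1}=c_i'$\quad($1\le i\le r$);
\item[(2)] $wt_{\lambda_i}w=t_{\lambda_i}^{-1}$\quad($1\le i\le r$);
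\item[(3)] $q_j=v_j(t_3h_0t_3^{-1})$\quad($1\le j\le s$).
\end{itemize}
Then $G$ is finitely presented.

By Lemmas \ref{line} and \ref{sc}, Proposition \ref{glue} applies to $\varphi$ and provides a group $\Gamma\supset P$. The maps $Q\to P$ and $t_y\mapsto T_y$ define a homomorphism $G\to\Gamma$. Indeed, (1) holds in $\Gamma$ by Proposition~\ref{glue}(c), and (2) holds by Proposition~\ref{glue}(b). We also have $T_3\varphi(h_0)T_{-3}=\varphi(h_3)$ by (c), so (3) holds by the definition of $P$. This proves (D), and shows that $Q$ embeds into $G$.

Let $h=t_3h_0t_3^{-1}\in G$. As $w$ commutes with $h_0$ in $Q$, relations (2) give $whw=t_3^{-1}h_0t_3$. By (3), $Q$ is contained in $\langle h,whw\rangle$. This proves (A).

A homomorphism $G\to\R$ vanishes on $Q$ by Property (T), and on the $t_y$ by (2). This proves (C).

It remains to prove (B). By \eqref{erel}, for $n\in\Z$ and $y=\pi_i^n(0)$, we have in $Q$
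\[h_y=c_i^n\,h_0\,c_i^{-n},\qquad h_{y+\lambda_i}=(c_i')^n\,h_{\lambda_i}\,(c_i')^{-n}.\]
Since $\pi_i$ has a single orbit, (1) implies that $t_{\lambda_i}h_yt_{\lambda_i}^{-1}=h_{y+\lambda_i}$ for all $y\in S_i$, that is, whenever $y$ and $y+\lambda_i$ both lie in $S$. Now write any $y\in S$ as a sum of terms $\pm\lambda_i$. We can order the terms so that all partial sums lie in $S$: while terms of both signs remain, take a negative one if the current sum is positive and a positive one otherwise; after that, the partial sums move monotonically to $y$. Following these steps, we obtain $t_yh_0t_y^{-1}=h_y\in Q$.
\end{proof}

\begin{remark}\label{contain}
Given a finitely presented group $H$, we can apply Lemma~\ref{higman} to $(B\rtimes\langle w\rangle)\times H$. Then $Q$, and hence $G$, contains $H$.
\end{remark}

\section{Property (FA)}

In this part, we prove Theorems \ref{t1}, \ref{rigid} and \ref{comp}. We fix $G$ as in Proposition~\ref{group}; only the properties listed there will be used.

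\begin{lemma}\label{strip}
Let $\chi_1,\dots,\chi_k:\Lambda\to\R$ be homomorphisms, none of which is a real multiple of the inclusion. There is a sequence $(y_n)$ in $\Lambda\cap[-\frac12,\frac12]$ such that, for each $j$, the sequence $\chi_j(y_n)$ tends to $+\infty$ or to $-\infty$.
\end{lemma}

\begin{proof}
View $\Lambda$ as a lattice in $\Lambda\otimes\R$. The inclusion extends to a linear form $\ell$, and the $\chi_j$ extend to linear forms, none of which vanishes identically on $\ker\ell$. Pick $v\in\ker\ell$ with $\chi_j(v)\ne0$ for all $j$, and lattice points $y_n$ at bounded distance from $nv$. Then $\ell(y_n)$ is bounded. Subtracting from $y_n$ bounded multiples of the element $1\in\Lambda$, we get $|\ell(y_n)|\le\frac12$, while $\chi_j(y_n)-n\chi_j(v)$ remains bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
The first assertion is (D), which also shows that $y\mapsto t_y$ is injective. Let $G$ act on an $\R$-tree $T$ without a fixed point. Since Property (T) implies Property~\FR\ \cite[Chap.~6]{HV}, the subgroup $Q$ fixes a point $o$. By (B), $h_0$ fixes $t_yo$ for all $y\in S=-S$. So it fixes pointwise the subtree $C$ spanned by these points. Being finitely generated and abelian, $\Lambda$ either fixes a point of $T$ or acts on an invariant line by translations, not all trivial.
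\begin{itemize}
\item Suppose that the closed subtree $T^\Lambda$ of fixed points is non-empty, and let $p$ be its point closest to $o$. For each $i$, the points of $[p,o]$ fixed by $t_{\lambda_i}$ form a segment starting at $p$. The intersection of these finitely many segments is $\{p\}$, so one of them is $\{p\}$. For this $i$, the segments $[p,o]$ and $[p,t_{\lambda_i}o]$ meet only at $p$. Hence $p\in[o,t_{\lambda_i}o]\subset C$. So $h_0$ fixes $p$, and by (A) so does $G$, a contradiction.

\item Thus $\Lambda$ translates a line $\mathcal{L}$ through a non-zero homomorphism $\chi:\Lambda\to\R$, and $\|t_y\|=|\chi(y)|$. Suppose that $\chi$ is not a multiple of the inclusion, and take $(y_n)$ as in Lemma~\ref{strip}. The projections of $t_{y_n}o$ and $t_{-y_n}o$ to $\mathcal{L}$ tend to opposite ends, so $\mathcal{L}\subset C$. Therefore $h_0$ fixes $\mathcal{L}$ pointwise. By (A), the whole group $G$ acts on $\mathcal{L}$ by translations, so $\chi$ extends to $G$. This contradicts (C).
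\end{itemize}
Hence $\chi$ is a non-zero multiple of the inclusion, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Apply Theorem \ref{rigid} to $\Lambda=\Z+\sqrt2\,\Z$. Translation lengths on a simplicial tree are integers, and there is no $\kappa>0$ for which $\kappa$ and $\kappa\sqrt2$ are both integers. So $G$ has Property~(FA).
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
If $\alpha$ is rational, the group $\Z$ has suitable elements $a,b$. If $\alpha$ is irrational and computable, apply Theorem~\ref{rigid} to $\Z+\alpha\Z$, with $a=t_1$ and $b=t_\alpha$.

Conversely, let $H$ be a finitely presented group with elements $a,b$ as in the statement. Choose an action of $H$ on a pointed $\R$-tree without a fixed point, scaled so that $\|a\|=1$, and an integer $D$ bounding the displacement of the basepoint by the generators. Introduce a real unknown $L(g)\in[0,Dn]$ for each word $g$ of length $n$ in the generators and their inverses. Consider the following system of closed conditions: $L(g)=L(g')$ whenever $g=g'$ in $H$; the axioms of a length function; and $\|a\|=1$, where $\|\cdot\|$ is given by \eqref{tl}. This system is recursively enumerable and has a solution. By Chiswell's theorem, every solution comes from an action of $H$ without a fixed point, so it satisfies $\|b\|=\alpha$.

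Thus a rational number $q$ is smaller than $\alpha$ if and only if the system becomes inconsistent when we add the condition $\|b\|\le q$. By compactness, this happens if and only if a finite subsystem is inconsistent. A finite subsystem is a Boolean combination of linear inequalities with rational coefficients, so its consistency is decidable. Hence the set of rationals smaller than $\alpha$ is recursively enumerable. By the same argument, so is the set of rationals greater than $\alpha$. Therefore $\alpha$ is computable.
\end{proof}

\section{Property (FW)}

A subset $Y$ of a $G$-set is {\it commensurated} if the symmetric difference $Y\triangle gY$ is finite for all $g\in G$. We use the following standard facts, for which we refer to \cite{Cfw}.
\begin{itemize}
\item A group has Property (FW) if and only if, in each of its actions on a set, every commensurated subset differs from an invariant subset by a finite set. For a finitely generated group, it is enough to consider transitive actions.
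\item If $Y$ is commensurated, then $\nu(g)=\#(Y-gY)-\#(gY-Y)$ defines a homomorphism $\nu:G\to\Z$, which is unchanged if $Y$ is modified by a finite set.
\item Let a finitely generated abelian group $A$ act on itself by translations, and let $\chi:A\to\Z$ be onto. If $Y\subset A$ is commensurated and neither finite nor cofinite, then $A$ has two ends; so $\chi$ has finite kernel, and $Y$ differs from $\{\chi>0\}$ or from $\{\chi<0\}$ by a finite set.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{fw}]
Let $G$ be as in Proposition \ref{group}. Let $X$ be an infinite transitive $G$-set and $Y\subset X$ a commensurated subset; we have to show that $Y$ is finite or cofinite. As $Q$ has Property~(FW), we may assume that $Y$ is $Q$-invariant. By (B), its indicator function then satisfies
\begin{equation}\label{inv}
1_Y(t_yh_0x)=1_Y(t_yx)\qquad(y\in S,\ x\in X).
\end{equation}

Call a $\Lambda$-orbit {\it mixed} if it meets both $Y$ and its complement. A mixed orbit meets one of the finite sets $Y\triangle t_{\lambda_i}Y$, so there are finitely many of them. Let $\Lambda_0$ be a finite index subgroup of $\Lambda$ acting trivially on the finite mixed orbits. It is dense in $\R$, so there is a set $Z\subset\Lambda\cap[-\frac12,\frac12]$ of representatives of $\Lambda/\Lambda_0$.

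Identify each infinite mixed orbit $O$ with a quotient group of $\Lambda$, and choose a homomorphism $\chi_O$ from this quotient onto $\Z$. Viewed on $\Lambda$, it is not a multiple of the inclusion. By Lemma~\ref{strip}, after changing the signs of some $\chi_O$, we have a sequence $(y_n)$ in $\Lambda\cap[-\frac12,\frac12]$ with $\chi_O(y_n)\to+\infty$ for all $O$. Define
\[f_\pm(x)=\lim_{n\to\infty}\frac1{\#Z}\sum_{z\in Z}1_Y(t_{z\pm y_n}x),\qquad f=(f_+,f_-).\]
These limits exist and are constant on each $\Lambda$-orbit $O$, as the following list shows.
\begin{itemize}
\item[(1)] If $O$ is not mixed, then $f=(0,0)$ or $(1,1)$, according as $O$ is disjoint from $Y$ or contained in $Y$.
\item[(2)] If $O$ is mixed and finite, then $f_+=f_-=\#(Y\cap O)/\#O$, which lies strictly between $0$ and $1$.
\item[(3)] If $O$ is mixed and infinite, and $Y\cap O$ is finite or cofinite in $O$, then $f=(0,0)$ or $(1,1)$ respectively, because $t_{z\pm y_n}x$ leaves every finite set.
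\item[(4)] Otherwise, the kernel of $\chi_O:O\to\Z$ has finite order $k_O$, and $Y\cap O$ differs by a finite set from $\{\chi_O>0\}$ or $\{\chi_O<0\}$. Then $f=(1,0)$ or $(0,1)$ respectively.
\end{itemize}
Since $z\pm y_n\in S$, equation \eqref{inv} shows that $f$ is also invariant under $h_0$. By (A) and transitivity, $f$ is constant on $X$.

If case (2) occurred, all orbits would be finite and mixed, and $X$ would be finite. If case (4) occurred, all orbits would be of this kind, with the same choice of sign. We would then have
\[\nu(t_y)=\pm\sum_Ok_O\,\chi_O(y),\]
which is non-zero for $y=y_n$ and $n$ large, contradicting (C). So $f=(0,0)$ or $f=(1,1)$. As there are only finitely many mixed orbits, $Y$ is finite in the first case and cofinite in the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp}]
Let $G$ be as above. Any group mapping onto $G$ acts on an $\R$-tree without a fixed point.

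Every finitely presented group is the quotient of a torsion-free hyperbolic group by a normal subgroup with Property~(T) (Ollivier and Wise \cite{OW}; see also \cite[Corollary~1.2]{BO}). Write $G=H/N$ in this way. Let $X$ be a transitive $H$-set and $Y$ a commensurated subset, which we may assume to be $N$-invariant. All $N$-orbits in $X$ have the same cardinality. If they are infinite, the finite $N$-invariant sets $Y\triangle gY$ are empty, so $Y$ is invariant. If they are finite, then $Y$ is the preimage of a commensurated subset of the transitive $G$-set $N\backslash X$, so $Y$ is finite or cofinite by Theorem~\ref{fw}. Hence $H$ has Property~(FW).

For the second group, we adapt the original construction of Rips \cite{Rips}. Take a finite presentation of $G$ with non-empty reduced relators, and two new generators $a,b$. Let $\rho_1,\dots,\rho_l$ be the list consisting of these relators and of the words $g^{\varepsilon}ag^{-\varepsilon}$ and $g^{\varepsilon}bg^{-\varepsilon}$, where $g$ is one of the old generators and $\varepsilon=\pm1$. For a large integer $m$, let $H'$ be the group on the old and new generators with relators
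\[a^{20},\quad b^{20},\quad(ab)^{20},\quad\text{and}\quad\rho_j\prod_{n=jm+1}^{jm+m}(ab^{-1})^nab^{-2}\quad(1\le j\le l).\]
Pieces of the first three relators have length at most $2$. The other relators have length at least $2m^2$, while their pieces have length $O(m)$, since no piece contains a subword $b^{-2}(ab^{-1})^nab^{-2}$ or its inverse. So the presentation satisfies $C'(1/6)$ when $m$ is large.

The subgroup $\langle a,b\rangle$ is normal in $H'$, with quotient $G$. It has Property~(FA) because $a$, $b$ and $ab$ have finite order \cite[I.6.5]{S}. Property (FA) is stable under extensions \cite[I.6.3]{S}, so $H'$ has it. Finally, a finitely presented $C'(1/6)$ group is hyperbolic and acts properly and cocompactly on a CAT(0) cube complex \cite{Wise}. It is therefore virtually special \cite{Agol}, and embeds into some $\textnormal{SL}_n(\Z)$ \cite{HW}.
\end{proof}

\end{document}
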